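\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\M{{\mathcal M}}
\def\G{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\tX{{\widetilde X}}
\def\tY{{\widetilde Y}}
\def\Lb{{\overline L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

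\begin{document}
\title{A pro-$p$ anabelian theorem for ordinary curves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometrically pro-$p$ form of Grothendieck's anabelian isomorphism conjecture for non-isotrivial ordinary curves of genus $g\geq 2$ over finitely generated fields of characteristic $p$. In particular, such a curve is determined up to Frobenius twist by an outer Galois action on a free pro-$p$ group of rank $g$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $K$ be a field finitely generated over $\F_p$, with separable closure $K^s$ and Galois group $G_K$. Unless we say otherwise, a curve is smooth, projective, geometrically connected and of genus at least two. Given a curve $X$ over $K$ and a set of primes $\Sigma$, the maximal pro-$\Sigma$ quotient $\Delta_X^{\Sigma}$ of $\pi_1(X_{K^s})$ defines a quotient $\Pi_X^\Sigma$ of $\pi_1(X)$:
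$$1\rightarrow \Delta^\Sigma_X\rightarrow \Pi^\Sigma_X\rightarrow G_K\rightarrow 1.$$
The pro-$\Sigma$ form of Grothendieck's anabelian conjecture asks whether this extension determines $X$. The relative Frobenius $X\to X^{(p)}$ induces an isomorphism of fundamental groups, so we can only hope to recover $X$ up to Frobenius twist.

We recall what is known. When $\Sigma$ contains all primes, the conjecture is a theorem of Tamagawa \cite{Ta} for affine curves over finite fields, of Mochizuki \cite{Mo2} for projective curves over finite fields, and of Stix \cite{St1,St2} for non-isotrivial curves over $K$. The structure of $\pi_1(X_{K^s})$ is unknown, and this led Sa\"idi and Tamagawa to ask, over finite fields, whether a better understood quotient would do \cite[Question 0.1]{ST2}. They showed that one may discard $p$ \cite{ST1}, and more generally any set of primes that is small in a suitable sense \cite{ST2}. Building on this, Tsujimura \cite{Tsj} extended Stix's theorem to the complement of a finite set of primes containing $p$. All these results use infinitely many primes different from $p$. Over a $p$-adic field, on the other hand, Mochizuki \cite{Mo1} proved that the single prime $p$ suffices. The counterpart of his theorem in equal characteristic is the following question.

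\begin{quest}\label{quest}
Does the anabelian conjecture hold over $K$ for $\Sigma=\{p\}$?
\end{quest}

From now on $\Sigma=\{p\}$, and we drop it from the notation. By a theorem of Shafarevich, $\Delta_X$ is a free pro-$p$ group whose rank is the $p$-rank of $X$. It can be trivial, so some hypothesis is needed. We assume that $X$ is \emph{ordinary}, that is, that its $p$-rank equals its genus. This holds on a dense open subset of the moduli space of curves. Even then the usual tools are missing: $H^2(\Delta_X,\Z/p)=0$, so there are no Chern classes or Poincar\'e duality, and $\mu_p$ is not \'etale, so there is no Kummer theory. The results that we know of concern the abelianisation of $\Delta_X$. Its Galois action determines the Jacobian up to isogeny, by work of Hartl and P\'al \cite{HP}, Tsuzuki \cite{Tsz} and D'Addezio \cite{DA}.

\subsubsection*{Main results} We answer Question \ref{quest} for ordinary curves, for every $p$ and in every genus $g\geq 2$. A curve is \emph{isotrivial} if over $\overline K$ it descends to $\overline\F_p$.

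\begin{thm}[Pro-$p$ anabelian theorem]\label{main}
Let $X$ and $Y$ be ordinary curves over $K$, with $X$ non-isotrivial. Let
$$\alpha:\Pi_X\rightarrow\Pi_Y$$
be an isomorphism of profinite groups over $G_K$. Then there are unique integers $m,n\geq 0$ with $\min(m,n)=0$, and a unique $K$-isomorphism
$$f:X^{(p^m)}\rightarrow Y^{(p^n)},$$
such that $f$ induces $\alpha$ up to conjugation by $\Delta_Y$.
\end{thm}

The following consequences are proved in Section \ref{proof}.

\begin{cor}\label{cor}
Let $X$ be a non-isotrivial ordinary curve over $K$.
\begin{enumerate}
\item The centraliser of the image of $G_K$ in $\Out(\Delta_X)$ is the finite group $\Aut_K(X)$.
\item Let $\Sigma$ be any set of primes containing $p$, and $Y$ any curve over $K$ of the same genus as $X$. If $\Pi_X^\Sigma\simeq\Pi_Y^\Sigma$ over $G_K$, then one of $X$ and $Y$ is a Frobenius twist of the other.
\item Let $Y$ be an ordinary curve over another finitely generated field of characteristic $p$. If $\Pi_X\simeq \Pi_Y$ as profinite groups, then the perfections of $X$ and $Y$ are isomorphic schemes.
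\end{enumerate}
\end{cor}

Theorem \ref{main} fails in genus one, because of isogenies of degree prime to $p$. It also fails for an ordinary curve coming from a finite field, where the $\widehat\Z$-powers of Frobenius give uncountably many outer automorphisms. We do not treat non-ordinary curves, or open homomorphisms that are not isomorphisms.

\subsubsection*{Strategy of the proof} The proof has a global part and a local part.

In the global part we recover the $\mu_{p^m}$-torsors, which the \'etale fundamental group does not see directly. The Jacobian of each $p$-cover of $X$ is ordinary, and the extension class of its $p$-divisible group is a symmetric pairing $Q^X$ on its \'etale Tate module. The theorem of Tsuzuki and D'Addezio shows that $Q^X$ and $Q^Y$ differ by a $\Q_p$-linear map, but this map depends on the cover and its denominators are not controlled. We vary the cover in an abelian tower and use Frobenius weights to show that all these maps are one scalar. After a Frobenius twist the scalar is a unit. It follows that $X$ and $Y$ have the same torsors under extensions of \'etale $p$-groups by multiplicative $p$-groups.

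The local part follows the outline of Mochizuki's proof in \cite{Mo1}. Starting from a point of $X$, he shows that the associated section of $\Pi_Y$ is geometric on Jacobians, finds line bundles of degree prime to $p$ on covers of $Y$, obtains points over tame extensions, and deduces that polynomial relations between differentials are preserved. His steps rest on $p$-adic Hodge theory, and each needs a different proof here. We work at a place where $X$ has non-ordinary stable reduction. At such a place the Verschiebung contracts some of the differentials, as in Igusa's theorem on elliptic curves with supersingular reduction \cite{Ig}. With the help of Raynaud's uniformisation, this shows that a point over a tame extension which lifts far up the tower has nearly prescribed logarithmic derivatives. These derivatives, which are familiar from $p$-descent \cite{Vo}, take the place of the Hodge--Tate decomposition.

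\subsubsection*{Organisation of the paper} Section \ref{av} reviews Serre--Tate pairings, and Section \ref{tower} describes them in the pro-$p$ tower of a curve. In Section \ref{recover} we recover them from the Galois action. In Sections \ref{torsors} and \ref{tame} we transport torsors from $X$ to $Y$ and produce points over tame extensions. Section \ref{local} studies differentials at a place of non-ordinary reduction, and Section \ref{proof} completes the proof.

\section{Serre--Tate pairings of ordinary abelian varieties}\label{av}

Cohomology of group schemes is always flat cohomology. Let $k$ be a field of characteristic $p$, and put
$$U=\varprojlim_m k^{s\times}/(k^{s\times})^{p^m},\qquad A=k^{s\times}\otimes\Q_p/\Z_p=\varinjlim_m H^1(k^s,\mu_{p^m}).$$
We write these groups additively. The group $U=\Hom(\Q_p/\Z_p,A)$ is torsion free and $p$-adically complete, so it embeds in a product of copies of $\Z_p$. An element $v\in U$ gives elements $v/p^m\in A$.

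Let $B$ be a principally polarised ordinary abelian variety over $k$, and let $T=\varprojlim B[p^m](\overline k)$ be its \'etale Tate module. Write $F$ and $V$ for Frobenius and Verschiebung. The map $F^m$ identifies $T/p^m$ with $\ker V^m\subset B^{(p^m)}(k^s)$. The Weil pairing identifies $T/p^m$ with the character group of $B[F^m]$. Pushing out the $B[F^m]$-torsor $F^m:B\to B^{(p^m)}$ by a character $a\in T/p^m$, we get a class
$$u_a\in H^1(B^{(p^m)}_{k^s},\mu_{p^m}).$$
The values $u_a(b)$ at the points $b\in\ker V^m$ form the \emph{Serre--Tate pairing}
$$Q_B:T\times T\rightarrow U,\qquad Q_B(a,b)\equiv u_a(b) \pmod{p^m}.$$
It is the class of the connected-\'etale sequence of $B[p^\infty]$ over $k^s$. It is Galois equivariant, and it is symmetric by the self-duality of $B[p^\infty]$ (compare \cite{Ka}). A homomorphism $\psi:B[p^\infty]\to B'[p^\infty]$ and its transpose $\psi^t$ induce maps of Tate modules satisfying
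\begin{equation}\label{funct}
Q_{B'}(a,\psi b)=Q_B(\psi^t a,b).
\end{equation}
Conversely, every pair of Galois equivariant maps $T\to T'$ and $T'\to T$ satisfying \eqref{funct} comes from a unique homomorphism of $p$-divisible groups over $k$. Taking $\psi=F$ gives
\begin{equation}\label{twist}
Q_{B^{(p)}}(Fa,Fb)=p\,Q_B(a,b).
\end{equation}

\begin{lem}\label{nonzero}
If $J$ is the Jacobian of a non-isotrivial ordinary curve over $K$, then $Q_J\neq 0$.
\end{lem}
\begin{proof}
Suppose $Q_J=0$. Then over $K^s$ the subgroup $J[F^m]$ of $J[p^m]$ has an \'etale complement, which is maximal isotropic. The quotient $J_m$ of $J$ by this complement is principally polarised, and $J\simeq J_m^{(p^m)}$ with its polarisation. Hence the point of $J$ in the coarse moduli space has coordinates in $\bigcap_m (K^s)^{p^m}=\overline\F_p$. By Torelli's theorem the curve is isotrivial.
\end{proof}

We use two theorems on $p$-divisible groups over finitely generated fields. The first is de Jong's theorem \cite[Theorem 2.6]{dJ2}: for abelian varieties $B,B'$ over $K$,
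\begin{equation}\label{dejong}
\Hom(B,B')\otimes\Z_p=\Hom(B[p^\infty],B'[p^\infty]).
\end{equation}
The second is due to Tsuzuki \cite{Tsz} on curves and to D'Addezio \cite[Theorem 1.2.2]{DA} in general.

\begin{thm}[Tsuzuki, D'Addezio]\label{hull}
Let $\mathcal E$ be an overconvergent $F$-isocrystal with constant slopes on a smooth variety over a perfect field. Let $\mathcal N$ be a convergent subobject, and $\overline{\mathcal N}$ the smallest overconvergent subobject containing it. Then $\mathcal N$ and $\overline{\mathcal N}$ have the same first step of the slope filtration.
\end{thm}

\begin{cor}\label{lift}
Let $B$ and $B'$ be ordinary abelian varieties over $K$. Every Galois equivariant map between their \'etale Tate modules has a non-zero integer multiple that lifts to a homomorphism $B[p^\infty]\to B'[p^\infty]$.
\end{cor}
\begin{proof}
Spread $B$ and $B'$ out to ordinary abelian schemes over a smooth variety over $\F_p$. Their Dieudonn\'e $F$-isocrystals $\mathcal E$ and $\mathcal E'$ are overconvergent \cite{Et}, and are semisimple as overconvergent $F$-isocrystals; see \cite{Pa} over curves and the proof of \cite[Theorem 5.1.6]{DA} in general. The given map corresponds to a map $h:\mathcal E_0'\to\mathcal E_0$ of unit-root parts. Let $\mathcal N\subset \mathcal E'\oplus\mathcal E$ be its graph.

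By Theorem \ref{hull} the unit-root part of $\overline{\mathcal N}$ is $\mathcal N$, so $\overline{\mathcal N}\cap\mathcal E$ has no unit-root part. A complement of $\overline{\mathcal N}\cap\mathcal E$ in $\overline{\mathcal N}$ therefore contains $\mathcal N$, and by minimality $\overline{\mathcal N}\cap\mathcal E=0$. Thus $\overline{\mathcal N}$ is the graph of a map from a direct summand of $\mathcal E'$ to $\mathcal E$, and $h$ extends to $\mathcal E'\to\mathcal E$. We conclude by the full faithfulness of the Dieudonn\'e functor \cite{BM}.
\end{proof}

\section{The pro-$p$ tower of an ordinary curve}\label{tower}

Let $X$ be an ordinary curve of genus $g$ over any field $k$ of characteristic $p$. Let $\tX\to X_{k^s}$ be its maximal pro-$p$ \'etale cover, so that $\Delta=\Aut(\tX/X_{k^s})$ and $\Pi=\Aut(\tX/X)$. For an open subgroup $H\subset \Delta$, put $X_H=\tX/H$ and let $J_H$ be its Jacobian. The rank of the free pro-$p$ group $H$ and the genus of $X_H$ both equal $1+[\Delta:H](g-1)$, so $J_H$ is ordinary. Its \'etale Tate module is $T_H=H^{\mathrm{ab}}$, and we write $Q_H$ for its Serre--Tate pairing.

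For $H'\subset H$, the norm $J_{H'}\to J_H$ induces the natural map $i_*:T_{H'}\to T_H$. Its transpose, the pull-back, induces the transfer $\tr:T_H\to T_{H'}$. Hence
\begin{equation}\label{proj}
Q_{H'}(\tr a,b)=Q_H(a,i_*b).
\end{equation}
We put $D=\varinjlim_H T_H\otimes\Q_p/\Z_p$, with the transfers as transition maps. We write $H(m)$ for the kernel of $H\to T_H/p^m$.

\subsection{Fox coordinates}\label{fox} Let $\gamma_1,\dots,\gamma_g$ be a basis of $\Delta$. For $h\in\Delta$ there are unique $h_i\in\Z_p[[\Delta]]$ with $h-1=\sum_i(\gamma_i-1)h_i$. If $H$ is open and normal with quotient $G$, then $h\mapsto (h_i)$ gives the usual identification
$$T_H=\Big\{a\in\Z_p[G]^g:\sum_i(\gamma_i-1)a_i=0\Big\}.$$
Conjugation by $\gamma$ becomes $(a_i)\mapsto(a_i\gamma^{-1})$. If we view elements of $\Z_p[G]$ as functions on $\Delta$, the transfers become inclusions. In particular they are injective modulo $p$, and
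$$T_H\otimes\Q_p/\Z_p\subset D\subset\mathcal C^g,$$
where $\mathcal C$ is the group of locally constant functions $\Delta\to\Q_p/\Z_p$. A bar denotes the involution $\gamma\mapsto\gamma^{-1}$ of a group ring. Everything in this section applies equally to an open subgroup in place of $\Delta$.

\subsection{Multiplicative torsors on the tower} Consider the discrete $\Pi$-module
$$\M=\M_X=\varinjlim_m H^1(\tX,\mu_{p^m}).$$
Since $\tX$ is reduced, $\M[p^m]=H^1(\tX,\mu_{p^m})$. A class $u\in\M$ has a value $u(\tilde x)\in A$ at each point $\tilde x\in\tX(k^s)$.

\begin{lem}\label{seq}
There is an exact sequence of $\Pi$-modules $0\to A\to\M\to D\to 0$. If $u\in \M$ maps to $a/p^m$ with $a\in T_H$, then
\begin{equation}\label{conn}
u-hu=Q_H(a,h)/p^m\qquad\text{for all } h\in H.
\end{equation}
\end{lem}
\begin{proof}
The Kummer sequence shows that $\M/A=\Pic(\tX)[p^\infty]$, which is a subgroup of $D$. Fix $\tilde x\in\tX(k^s)$. The Abel--Jacobi map of $X_H$ based at the image of $\tilde x$ lifts through $V^m$ to a unique map
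$$\iota:\tX\rightarrow J_H^{(p^m)}\quad\text{with }\iota(\tilde x)=0.$$
For $h\in H$, the point $\iota(h\tilde x)\in\ker V^m$ is the class of $h$. Up to a universal sign, the line bundle of $u_a$ is the pull-back under $V^m$ of the line bundle on $J_H$ given by the $p^m$-torsion point $a$. We fix the sign of $\M\to D$ so that $\iota^*u_a$ maps to $a/p^m$. This shows that $\M\to D$ is onto. The element $h^{-1}\iota^*u_a-\iota^*u_a$ lies in $A$, and its value at $\tilde x$ is $u_a(\iota(h\tilde x))=Q_H(a,h)/p^m$. Applying $h$ gives \eqref{conn}.
\end{proof}

\begin{lem}\label{measure}
There are $U$-valued measures $\rho_{ij}$ on $\Delta$ such that, for all open normal $H$ and all $a,b\in T_H$,
$$Q_H(a,b)=\sum_{i,j}\int a_i\bar b_j\,d\rho_{ij}.$$
Here the product $a_i\bar b_j$ is taken in $\Z_p[\Delta/H]$.
\end{lem}
\begin{proof}
Fix $\tilde x\in\tX(k^s)$. The map $u\mapsto((1-\gamma_j)u)(\tilde x)$ kills $A$, so it defines $\rho_j:D\to A$. As $A$ is divisible, $\rho_j$ extends to $\mathcal C^g$. Its components $\rho_{ij}\in\Hom(\mathcal C,A)$ are $U$-valued measures. For $b\in H$ we have $1-b=\sum_j(1-\gamma_j)b_j$, so \eqref{conn} gives $Q_H(a,b)/p^m=\sum_j\rho_j(b_j\cdot a/p^m)$. The coordinates of $b_j\cdot a$ are the $a_i\bar b_j$.
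\end{proof}

The next lemma will show that the pairings $Q_H$ together determine $\M$.

\begin{lem}\label{split}
Let $0\to A\to\M'\to D\to 0$ be an extension of discrete $\Delta$-modules. Suppose that each open normal subgroup $H$ acts trivially on the preimage $\M'_H$ of $D_H=T_H\otimes\Q_p/\Z_p$. Then the extension has a unique $\Delta$-equivariant splitting.
\end{lem}
\begin{proof}
It suffices to show that $A$ maps isomorphically onto the coinvariants $\M'_\Delta$. Let $H$ be open and normal of rank $r\geq 3$, and put $H'=H(m)$ and $G'=\Delta/H'$. The transfer to $T_{H'}$ of a basis element $h$ of $H$ is a sum of $p^{m(r-1)}$ conjugates of $h^{p^m}$. Hence the image of
$$\tr:(T_H)_\Delta\rightarrow(T_{H'})_\Delta$$
lies in $p^{m(r-1)}(T_{H'})_\Delta$. Letting $m$ grow we get $D_\Delta=0$, so $A\to\M'_\Delta$ is onto.

By Hopf's formula, the torsion subgroup of $(T_{H'})_\Delta$ is $H_2(G',\Z)$. It is killed by $[\Delta:H]p^m$, because $G'$ contains $(\Z/p^m)^r$ with index $[\Delta:H]$. For large $m$ the map $\tr$ is therefore zero on torsion subgroups. These torsion subgroups are $H_1(G',D_H)$ and $H_1(G',D_{H'})$. The kernel of $A\to(\M'_H)_\Delta$ is the image of the connecting map $H_1(G',D_H)\to A$, which factors through $H_1(G',D_{H'})$. So this kernel is zero, and in the limit $A\to\M'_\Delta$ is injective.
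\end{proof}

\section{Recovering the Serre--Tate pairings from the Galois action}\label{recover}

Let $X$, $Y$ and $\alpha$ be as in Theorem \ref{main}. We use $\alpha$ to identify $\Pi_X=\Pi_Y=\Pi$ and $\Delta_X=\Delta_Y=\Delta$. Each $T_H$ then carries two pairings $Q_H^X$ and $Q_H^Y$. This section proves the following.

\begin{thm}\label{scalar}
There is $c\in\Q_p^\times$ such that $Q^Y_H=c\,Q^X_H$ for every open subgroup $H\subset\Delta$.
\end{thm}

Every $H$ has the form $\Pi'\cap\Delta$ with $\Pi'$ open in $\Pi$, and $\Pi'$ defines models of $X_H$ and $Y_H$ over a finite extension of $K$. Corollary \ref{lift} and \eqref{funct} give an endomorphism $c_H$ of $T_H\otimes\Q_p$ with
\begin{equation}\label{cH}
Q_H^Y(a,b)=Q_H^X(c_Ha,b).
\end{equation}
The same holds with $X$ and $Y$ exchanged, so the two pairings have the same radical. They are non-zero by Lemma \ref{nonzero} and \eqref{proj}.

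\subsection{The pairing in an abelian tower} Fix $H$, with basis $\gamma_1,\dots,\gamma_r$. Let $P$ be the quotient of $T_H$ by the radical. It is a non-zero free $\Z_p$-module, and we put $P_\Q=P\otimes\Q_p$ and $R=\Z_p[[P]]$. Let $H_m$ be the kernel of $H\to P/p^m$. In Fox coordinates,
$$E:=\varprojlim_m T_{H_m}=\ker\Big(R^r\rightarrow R,\ a\mapsto\sum_i(\gamma_i-1)a_i\Big).$$
For either curve, and for $a,b\in T_{H_m}$, set
$$\langle a,b\rangle=\sum_{\gamma\in P/p^m}Q_{H_m}(\gamma\cdot a,b)\,\gamma\ \in\ U[P/p^m].$$
Lemma \ref{measure}, applied to $H$, gives elements $q_{ij}\in U[[P]]$ independent of $m$ such that
\begin{equation}\label{matrix}
\langle a,b\rangle=\sum_{i,j}a_i\bar b_j\,q_{ij}.
\end{equation}
The augmentation of $q_{ij}$ is $Q_H(\gamma_i,\gamma_j)$. In the limit we get a sesquilinear pairing $E\times E\to U[[P]]$. By its definition it is equivariant for the normaliser of $H$ in $\Pi$.

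\begin{lem}\label{generic}
There is a non-zero $f\in R$ with the following property: for each $a\in E$ there is $a'\in E$ such that $f\langle a,b\rangle^Y=\langle a',b\rangle^X$ for all $b\in E$.
\end{lem}
\begin{proof}
Embed $U$ in a product of copies of $\Z_p$. Then $a\mapsto(\langle a,b\rangle)_{b\in E}$ defines $R$-linear maps $\Theta^X$ and $\Theta^Y$ from $E$ to a product of copies of $R$. Let $s$ be the rank of $\Theta^X(E)$. As $E$ is finitely generated, we have to show that $\Theta^X(E)+\Theta^Y(E)$ also has rank $s$.

Let $\chi:P/p^m\to\overline\Q_p^\times$ be a non-trivial character, and let $a\in E$ have image $a_m\in T_{H_m}$. Both pairings on $T_{H_m}$ are invariant under $H$, so \eqref{cH} gives $\langle a_m,\cdot\rangle^Y=\langle a'',\cdot\rangle^X$ with $a''=c_{H_m}a_m$. The vector $\chi(a'')\in\overline\Q_p^{\,r}$ lies in the hyperplane $\sum(\chi(\gamma_i)-1)t_i=0$. This hyperplane is spanned by $\chi(E)$, since $E$ contains the vectors $(\gamma_j-1)e_i-(\gamma_i-1)e_j$, where $e_1,\dots,e_r$ is the standard basis. By \eqref{matrix}, $\chi(\Theta^Ya)$ lies in the span of $\chi(\Theta^XE)$, which has dimension at most $s$. Thus every minor of size $s+1$ formed from $\Theta^X(E)+\Theta^Y(E)$ vanishes at all non-trivial characters of finite order. Such an element of $R$ is zero.
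\end{proof}

\subsection{Weights}\label{weights} Let $S=\prod_{j\geq0}S_j$, where $S_j=\Sym^jP_\Q$. The map $R\to S$ given by $\gamma\mapsto\exp(\gamma)$ identifies $S$ with the completion of $R[1/p]$ at the augmentation ideal. It is flat, so $E_S=E\otimes_RS$ is the kernel of $S^r\to S$. Formula \eqref{matrix} extends each pairing to $E_S$, with values in $\prod_j U_\Q\otimes S_j$, where $U_\Q=U\otimes\Q_p$. Lemma \ref{generic} remains true for $E_S$ by linearity.

Spread a model of $J_H$ out to an ordinary abelian scheme. Let $\sigma\in\Pi$ be an element normalising $H$ that lifts the Frobenius of a closed point, with residue field $\F_q$. We say that a finite dimensional $\sigma$-module has \emph{weight} $w$ if its eigenvalues are algebraic, with all complex absolute values equal to $q^{w/2}$. Then $W=T_H\otimes\Q_p$ has weight one, and $S_j$ has weight $j$.

The module $R^r$ is obtained from the augmentation ideal of $\Z_p[[H]]$ by extending scalars to $R$. So $\sigma$ acts on $R^r$ and on $S^r$, compatibly with its action on $E$ and with the map $S^r\to S$. The graded pieces of $S^r$ for the maximal ideal of $S$ are the spaces $W\otimes S_j$, of weight $j+1$. Hence the weight one part of $S^r$ maps isomorphically to $W$, and gives a $\sigma$-equivariant identification $S^r=W\otimes S$. For reasons of weight, the map $S^r\to S$ becomes the $S$-linear extension of the projection $W\to P_\Q=S_1$. Thus
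$$E_S=\prod_iE_i,\qquad E_i=\ker(W\otimes S_i\rightarrow S_{i+1}).$$

Let $U_w\subset U_\Q$ be the sum of the finite dimensional $\sigma$-stable subspaces of weight $w$. The sum of the $U_w$ is direct. Choose a linear map $\varpi:U_\Q\to U_2$ that is the identity on $U_2$ and kills $U_w$ for $w\neq2$, and apply it to power series coefficient by coefficient. We extend $Q_H$ to $W\otimes S$ by $S$-bilinearity.

\begin{lem}\label{leading}
For either curve, $\varpi\langle a,b\rangle=(-1)^jQ_H(a,b)$ for all $a\in E_S$ and $b\in E_j$.
\end{lem}
\begin{proof}
By \eqref{matrix}, each coefficient involves only finitely many components of $a$, so we may take $a\in E_i$. The space $E_i\otimes E_j$ has weight $i+j+2$. By equivariance, the term of degree $l$ of $\langle a,b\rangle$ lies in $U_{i+j+2-l}\otimes S_l$. So $\varpi$ keeps exactly the term of degree $i+j$. By \eqref{matrix}, this term is $(-1)^jQ_H(a,b)$.
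\end{proof}

\begin{lem}\label{dich}
Suppose that the values of $Q_H^X$ do not lie on a line in $U_\Q$. Then $Q_H^Y$ is a scalar multiple of $Q_H^X$.
\end{lem}
\begin{proof}
We regard $Q^X=Q^X_H$ and $Q^Y=Q_H^Y$ as pairings on $P_\Q$ with zero radical. By \eqref{cH} we can write $Q^Y(a,b)=Q^X(ca,b)$ for an endomorphism $c$ of $P_\Q$. For a linear form $\xi$ on $P_\Q$, consider the condition
\begin{equation}\label{hyper}
\text{for each $a\in\ker\xi$ there is $a'\in\ker\xi$ with $Q^Y(a,b)=Q^X(a',b)$ for all $b\in\ker\xi$.}
\end{equation}
Over the fraction field of $S$, the module $E_S$ spans the kernel of the generic linear form on $P_\Q$, pulled back to $W$. So Lemmas \ref{generic} and \ref{leading} say that \eqref{hyper} holds for the generic $\xi$. Condition \eqref{hyper} is an equality between the ranks of two matrices. Hence it holds for all $\xi$ in a non-empty Zariski open subset $\Omega$ of $\Hom(P,\Q_p)$.

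Suppose that $c$ is not a scalar. After shrinking $\Omega$, no $\xi\in\Omega$ is an eigenvector of the transpose of $c$. For $\xi\in\Omega$ we can then choose $a\in\ker\xi$ with $\xi(ca)\neq0$. The vector $v_\xi=ca-a'$ is non-zero, and $Q^X(v_\xi,\cdot)$ vanishes on $\ker\xi$. Thus
$$Q^X(v_\xi,b)=\xi(b)\,w_\xi\qquad\text{for some non-zero } w_\xi\in U_\Q.$$
Fix $\xi_1\in\Omega$. Symmetry gives $\xi(v_{\xi_1})w_\xi=\xi_1(v_\xi)w_{\xi_1}$. Choose a basis of $\Hom(P,\Q_p)$ made of elements $\xi\in\Omega$ with $\xi(v_{\xi_1})\neq0$. For these, $w_\xi$ is a multiple of $w_{\xi_1}$, and the $v_\xi$ form a basis of $P_\Q$. Hence all values of $Q^X$ lie on the line through $w_{\xi_1}$, which is a contradiction.
\end{proof}

The excluded case occurs, for instance, when $J_H$ is isogenous to a power of an elliptic curve. We show that it cannot occur at all levels of the tower.

\begin{lem}\label{notline}
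For some $H$, the values of $Q_H^X$ do not lie on a line.
\end{lem}
\begin{proof}
We omit the superscript $X$. We first show that the rank of $Q_H$, that is, the rank of $P$, is unbounded. For $H'\subset H$, formula \eqref{proj} gives an orthogonal decomposition
$$T_{H'}\otimes\Q_p=\tr(T_H\otimes\Q_p)\oplus\ker i_*,$$
and the pairing on the first summand is $[H:H']Q_H$. Suppose that $Q_H$ has maximal rank. Shrinking $H$, we may assume that $H$ has rank $r\geq3$. Then $\ker i_*$ lies in the radical, so $Q_{H'}(a,b)=[H:H']^{-1}Q_H(i_*a,i_*b)$. For $H'=H(m)$ we have $i_*T_{H'}=p^mT_H$, so $p^{(2-r)m}Q_H$ takes values in $U$ for every $m$. This forces $Q_H=0$, which is false.

Choose $H$ such that $P$ has rank $n\geq3$, and suppose that the lemma fails. By \eqref{proj}, the values of all the $Q_{H_m}$ lie on the same line, which meets $U$ in some $\Z_pw$. We have $w\in U_2$, and $Q_H=wQ_0$ for a non-degenerate symmetric form $Q_0$ on $P_\Q$. The pairing $\langle\ ,\ \rangle/w$ on $E$ takes values in $R$. Since $\varpi w=w$, Lemma \ref{leading} gives
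$$\langle a,b\rangle/w=Q_0(a,b^-)\quad\text{in }S,$$
where $b\mapsto b^-$ acts on $E_j$ by $(-1)^j$. On the generic hyperplane of $P_\Q$ the form $Q_0$ has rank $n-1$. So we can choose $a_1,\dots,a_{n-1},b_1,\dots,b_{n-1}\in E$ with
$$\delta=\det\big(\langle a_i,b_j\rangle/w\big)\neq0\quad\text{in }R.$$

There is an injective linear map $\xi:P\to\overline\Q_p$ that is isotropic for the form dual to $Q_0$. To see this, write the dual form as $\sum d_i\xi_i^2$. Take a finite extension $k_0/\Q_p$ of degree at least $n-1$ over which $d_1\xi_1^2+d_2\xi_2^2$ is isotropic. Then $-d_n^{-1}\sum_{i<n}d_i\xi_i^2$ is a non-square on a non-empty open subset of $k_0^{n-1}$. Choose in it a point whose coordinates are linearly independent over $\Q_p$, and let $\xi_n\notin k_0$ be a square root of this non-square.

Consider the homomorphism $S\to\overline\Q_p[[t]]$ that sends $x\in P$ to $\xi(x)t$. It sends the images in $P_\Q\otimes S$ of the $a_i$ and $b_j^-$ into the hyperplane $\xi=0$, on which $Q_0$ has rank $n-2$. So it kills $\delta$. Viewing $\delta$ as a measure on $P$, this says that $\int\xi(x)^j\,d\delta(x)=0$ for all $j\geq0$. The function $\xi$ separates the points of $P$. By the non-archimedean Stone--Weierstrass theorem \cite{Kap}, polynomials in $\xi$ are dense in the continuous functions $P\to k_0(\xi_n)$. Hence $\delta=0$, which is a contradiction.
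\end{proof}

\begin{proof}[Proof of Theorem \ref{scalar}]
Let $H$ be as in Lemma \ref{notline}. By \eqref{proj}, Lemma \ref{dich} applies to every open subgroup of $H$, and the scalars that it gives are all equal. By \eqref{proj} again, the pairing of any open subgroup is determined by that of its intersection with $H$. The scalar is non-zero because $Q_H^Y\neq0$.
\end{proof}

\subsection{Normalisation}\label{norm} By \eqref{twist}, replacing a curve by its Frobenius twist multiplies all its pairings by $p$. We twist $X$ or $Y$ so that
$$c\in\Z_p^\times,$$
and we keep this assumption until the end of the proof of Theorem \ref{main}. The situation is now symmetric in $X$ and $Y$.

\begin{cor}\label{phi}
\begin{enumerate}
\item There is a $\Pi$-equivariant isomorphism $\varphi:\M_X\to\M_Y$ which is the identity on $A$ and is multiplication by $c^{-1}$ on $D$.
\item For each $H$ there is an isomorphism $\psi:J_{X,H}[p^\infty]\to J_{Y,H}[p^\infty]$ such that $\psi$ acts on $T_H$ by $1$ and $\psi^t$ acts by $c$. These isomorphisms are compatible with $\Pi$, with norms and with pull-backs, and they multiply the Weil pairings by $c$. Both $\psi$ and $\psi^{-1}$ are $\Z_p$-linear combinations of homomorphisms of abelian varieties.
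\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $\M'$ be the Baer difference of $\M_X$ and the pull-back of $\M_Y$ along $c^{-1}:D\to D$. By \eqref{conn} and Theorem \ref{scalar}, it satisfies the hypothesis of Lemma \ref{split}. Its $\Delta$-equivariant splitting is unique, and so is $\Pi$-equivariant.

(2) The pair $(1,c)$ satisfies \eqref{funct}, so it defines $\psi$. The compatibilities and the equality $\psi^t\psi=c$ follow from the uniqueness stated after \eqref{funct}. The last assertion is \eqref{dejong}, applied over a finite extension of $K$.
\end{proof}

\section{Torsors under finite group schemes}\label{torsors}

Let $L=\F_q((t))$ be a local field containing $K$. We will choose it in Section \ref{local}. From here on we extend scalars from $K^s$ to $L^s$, and write $\Pi$ for $\Pi\times_{G_K}G_L$. This does not change $\Delta$ or $D$. By Lemma \ref{seq}, the new module $\M$ is the push-out of the old one along the map between the groups $A$. Hence Corollary \ref{phi} remains true.

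An open subgroup $\Pi'\subset\Pi$ gives curves $X'=\tX/\Pi'$ and $Y'=\tY/\Pi'$ over the same finite separable extension $L'$ of $L$. We call them \emph{corresponding covers}.

\begin{defn}
A finite group scheme $\G$ over $L'$, not necessarily commutative, is \emph{admissible} if its identity component $\G^0$ is of multiplicative type and $\Gamma=\pi_0(\G)(L^s)$ is a $p$-group.
\end{defn}

Let $\G$ be admissible, and let $\Xi$ be the character group of $\G^0$. Each $b\in\Gamma$ acts on $\G^0$ by conjugation, and we denote the induced action on $\G^0$-torsors by a superscript $b$. The component of $\G_{L^s}$ above $b$ is a $\G^0$-torsor, with a class $[b]\in\Hom(\Xi,A)$.

\begin{lem}\label{pairs}
The category of $\G$-torsors on $X'$ is equivalent to the category of pairs $(Z,\theta)$, where $Z$ is a right $\Gamma$-torsor with a compatible continuous action of $\Pi'$, and $\theta:Z\to\Hom(\Xi,\M_X)$ is a $\Pi'$-equivariant map such that
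$$\theta(zb)=\theta(z)^b+[b]\qquad\text{for } z\in Z,\ b\in\Gamma.$$
The same holds on $Y'$ with $\M_Y$, and on $\Spec L'$ with $(G_{L'},A)$ in place of $(\Pi',\M_X)$.
\end{lem}
\begin{proof}
We have $H^1(\tX,\G^0)=\Hom(\Xi,\M_X)$. Since $\tX$ is reduced, a $\G^0$-torsor on $\tX$ has no non-trivial automorphism.

Pull a $\G$-torsor back to $\tX$. Its quotient by $\G^0$ is trivial, because $\Gamma$ is a $p$-group. Let $Z$ be the set of sections of this quotient, and let $\theta(z)$ be the class of the $\G^0$-torsor above $z$. This gives a pair as in the statement.

Conversely, given $(Z,\theta)$, take the disjoint union over $z\in Z$ of the $\G^0$-torsors on $\tX$ with classes $\theta(z)$. The displayed relation gives the isomorphisms that define an action of $\G$, and the equivariance of $\theta$ gives a descent datum to $X'$. All these isomorphisms are unique, so the associativity and cocycle conditions hold automatically. They are defined at a finite level of the tower, so the descent is effective. The same uniqueness shows that the two constructions are quasi-inverse. The other two cases are identical.
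\end{proof}

By the same uniqueness, a map of torsors that is equivariant for a homomorphism $\G\to\G_1$ is the same as an equivariant map $Z\to Z_1$ compatible with $\theta$ and $\theta_1$. The rule $(Z,\theta)\mapsto(Z,\varphi\theta)$ therefore gives the following.

\begin{prop}\label{Phi}
For corresponding covers $X',Y'$ and admissible $\G$, there is a bijection
$$\Phi:H^1(X',\G)\rightarrow H^1(Y',\G).$$
It commutes with products and homomorphisms of group schemes, with passage to smaller $\Pi'$, with deck transformations, and with pull-back from $\Spec L'$. In particular it is additive when $\G$ is commutative. \qed
\end{prop}

\section{Points over tamely ramified extensions}\label{tame}

Let $X',Y'$ be corresponding covers over $L'$, and let $J$ be the Jacobian of $X'$. We use $\psi$ to identify $J[p^\infty]$ with the $p$-divisible group of the Jacobian of $Y'$. For an $L'$-scheme $C$ we write $\mathbb H(C)=\varprojlim_mH^1(C,J[p^m])$. A morphism $f$ from $C$ to either Jacobian has a Kummer class $\kappa(f)\in\mathbb H(C)$, which is additive in $f$. Since $X'$ and $Y'$ are proper and geometrically integral, $\mathbb H(L')$ injects into $\mathbb H(X')$ and $\mathbb H(Y')$.

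The group $J(L')$ is the product of a pro-$p$ group and a finite group of order prime to $p$, and the second factor is the kernel of $\kappa$. We put
$$\mathcal K(L')=\kappa(J(L'))=\varprojlim_m J(L')/p^m\subset\mathbb H(L').$$
The quotient $\mathbb H(L')/\mathcal K(L')$ embeds in the Tate module of $H^1(L',J)$, so it is torsion free. By Corollary \ref{phi}(2) and Galois invariance, $\psi$ and $\psi^{-1}$ are $\Z_p$-linear combinations of homomorphisms defined over $L'$. So the two Jacobians give the same subgroup $\mathcal K(L')$.

For an $L'$-point $\mathfrak d$ of $\Pic^1$ of either curve, let $\kappa_{\mathfrak d}$ be the Kummer class of the Abel--Jacobi map based at $\mathfrak d$.

\begin{prop}\label{kummer}
If $x\in X'(L')$ and $y\in Y'(L')$, then $\Phi(\kappa_x)-\kappa_y\in\mathcal K(L')$.
\end{prop}
\begin{proof}
\emph{Step 1: the difference is constant.} Let $H=\Pi'\cap\Delta$. Modulo $p^m$, the pair attached to $\kappa_x$ is the set $Z$ of lifts $\iota:\tX\to J^{(p^m)}$ of the Abel--Jacobi map, with $\theta(\iota)(a)=\iota^*u_a$. The group $H$ acts on $Z$ by translations through $T_H/p^m$, and $\theta(\iota)(a)$ maps to $a/p^m\in D$. The same description holds for $\kappa_y$. Now $\psi$ acts by $c$ on characters and $\varphi$ acts by $c^{-1}$ on $D$. So in the pair attached to $\Phi(\kappa_x)-\kappa_y$, the group $H$ acts trivially and $\theta$ takes values in $\Hom(\Xi,A)$. By Lemma \ref{pairs} the difference lies in $\mathbb H(L')$.

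Let $\nu$ be the common degree of the canonical classes $K_{X'}$ and $K_{Y'}$. Let $a_X$ be the Kummer class of the map $x'\mapsto\nu x'-K_{X'}$, and define $a_Y$ in the same way. Then $\eta=\Phi(a_X)-a_Y$ lies in $\mathbb H(L')$, and it is congruent to $\nu(\Phi(\kappa_x)-\kappa_y)$ modulo $\mathcal K(L')$. It is therefore enough to show that $\eta$ is torsion. For this we may replace $L'$ by a finite separable extension. So we may assume that there are corresponding covers $\pi:X''\to X'$ and $\pi:Y''\to Y'$ that are Galois with group $\langle\tau\rangle$ of order $p$, are geometrically connected over $L'$, and have $L'$-points $x''$ and $y''$.

\emph{Step 2: a quadratic relation.} Let $J''$ be the Jacobian of $X''$. Let $b_X=\tau^*\kappa_{x''}-\kappa_{x''}$ be the Kummer class of the map $X''\to J''$, $x'\mapsto\tau x'-x'$, and define $b_Y$ in the same way. Since $\tau^*$ fixes constant classes, Step 1 for $X''$ and $Y''$ gives $\Phi(b_X)=b_Y$.

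The Poincar\'e biextension induces the Weil pairing \cite[III, Appendix C]{Mi}. So for a map $f$ to a Jacobian, the cup product $\kappa(f)\cup\kappa(f)\in H^2(\,\cdot\,,\mu_{p^m})$ is, up to a universal sign, the Chern class of the pull-back of the Poincar\'e bundle by $(f,f)$. This pull-back is the Deligne pairing of the family of divisors $f$ with itself. By adjunction it has class $-\nu(\nu+2)K_{X'}$ for the family $\nu x'-K_{X'}$. It has class $-2K_{X''}$ for the family $\tau x'-x'$, because $\tau$ has no fixed points. Since $\pi$ is \'etale, we get
\begin{equation}\label{quad}
2\,\pi^*(a_X\cup a_X)=\nu(\nu+2)\,b_X\cup b_X\quad\text{in }H^2(X'',\mu_{p^m}).
\end{equation}
The same relation holds for $a_Y$ and $b_Y$. The Weil pairings for $X$ and $Y$ differ by the same unit $c$ on $J$ and on $J''$, so we may use those for $X$ in both relations.

\emph{Step 3: transporting the relation.} Let $e$ and $e''$ be the Weil pairings of $J[p^m]$ and $J''[p^m]$. On $\G=J[p^m]\times J''[p^m]$ consider the pairing $\beta=2e-\nu(\nu+2)e''$. Viewed as a $2$-cocycle, it defines a central extension $\widetilde\G$ of $\G$ by $\mu_{p^m}$. Since $\beta$ is trivial on $\G^0\times\G^0$, the group scheme $\widetilde\G$ is admissible. The obstruction to lifting a $\G$-torsor to $\widetilde\G$ is its cup square for $\beta$. So \eqref{quad} says that $(\pi^*a_X,b_X)$ lifts to $\widetilde\G$. By Proposition \ref{Phi}, its image $(\pi^*(a_Y+\eta),b_Y)$ under $\Phi$ lifts as well. Subtracting the relation \eqref{quad} for $Y$, we obtain
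$$4\,\eta\cup\pi^*a_Y+2\,\eta\cup\eta=0\quad\text{in }H^2(Y'',\mu_{p^m}).$$
Now use the Leray spectral sequence of $Y''\to\Spec L'$. The class $\eta\cup\eta$ comes from $H^2(L',\mu_{p^m})$. The class $\eta\cup\pi^*a_Y$ lies in the first step of the filtration, and its image in $H^1(L',\Pic_{Y''}[p^m])$ is $\pm\nu\,\pi^*\eta$, where $\pi^*$ now denotes the pull-back map of Jacobians. Hence $4\nu\,\pi^*\eta=0$. Taking the norm gives $4p\nu\,\eta=0$ in $H^1(L',J[p^m])$ for every $m$. So $\eta$ is torsion.
\end{proof}

\begin{cor}\label{tamepoint}
If $X'$ has an $L'$-point, then $Y'$ has a point over a finite tamely ramified extension of $L'$.
\end{cor}
\begin{proof}
Let $x\in X'(L')$, and let $L''/L'$ be a finite Galois extension over which $Y'$ has a point. By Proposition \ref{kummer}, over $L''$ we have $\Phi(\kappa_x)=\kappa_{\mathfrak d}$ for some $\mathfrak d\in\Pic^1_{Y'}(L'')$. The left side is defined over $L'$. So $\kappa(\sigma\mathfrak d-\mathfrak d)=0$ for all $\sigma\in\Gal(L''/L')$, and $\sigma\mathfrak d-\mathfrak d$ has finite order prime to $p$. Thus $n\mathfrak d\in\Pic^n_{Y'}(L')$ for some $n$ prime to $p$.

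The obstruction to representing $n\mathfrak d$ by a divisor lies in the Brauer group of $L'$, so it vanishes over a finite unramified extension. Over that extension $Y'$ has a divisor of degree $n$, and hence a closed point of degree prime to $p$. Its residue field is tamely ramified over $L'$.
\end{proof}

\section{Differentials at a place of non-ordinary reduction}\label{local}

We now choose the local field $L$.

\begin{lem}
There is an embedding of $K$ in a local field $L=\F_q((t))$ such that $X_L$ has stable reduction $X_0$, and Frobenius is not bijective on $H^1(X_0,\cO)$.
\end{lem}
\begin{proof}
By \cite{dJ1}, after a finite extension of $K$ the curve $X$ extends to a stable curve over a smooth projective variety $\mathcal S$ over $\F_p$. Let $\lambda$ be the determinant of its Hodge bundle. A power of $\lambda$ is the pull-back of an ample bundle under the map from $\mathcal S$ to the minimal compactification of $\mathcal A_g$ \cite[V.2]{FC}. This map is not constant, so $\lambda$ is not torsion. Hence the Hasse invariant, a section of $\lambda^{p-1}$, vanishes at a closed point $s$. Send a system of local parameters at $s$ to algebraically independent elements of $t\F_q[[t]]$, where $\F_q$ is the residue field of $s$. This gives an injective local homomorphism $\cO_{\mathcal S,s}\to\F_q[[t]]$.
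\end{proof}

Fix such an $L$, and extend its absolute value to $\Lb$. An abelian variety over $\Lb$ has a semi-abelian model over the valuation ring. The model gives a norm on the Lie algebra, and a dual norm on invariant differentials. Homomorphisms do not increase these norms.

\subsection{Small differentials} We identify $T_H/p$ with a subgroup of $D[p]$. An element $d\in T_H/p$ is a character $J_H[F]\to\mu_p$. Its derivative is an invariant differential $\omega_d$ on $J_H$, which we also view as a differential on $X_H$. If $u\in\M[p]$ lifts $d$ and is given locally by a unit $f$, then $\omega_d=df/f$ on $\tX$, up to a universal sign. The map $d\mapsto\omega_d$ is injective and $\Delta$-equivariant on $D[p]$, and each $\omega_d$ is fixed by the Cartier operator.

\begin{defn}
An element $d\in D[p]$ is \emph{small} if, for some $H$, it lies in $T_H/p$ and $|\omega_d|<1$ on $J_H$.
\end{defn}

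If this holds for $H$ then it holds for all $H'\subset H$, since $\omega_d$ on $J_{H'}$ is the pull-back of $\omega_d$ by the norm map. So the small elements form a $\Delta$-stable subgroup. This subgroup is the same for $X$ and $Y$, because on $p$-torsion $\psi$ and $\psi^{-1}$ agree with homomorphisms of abelian varieties.

\begin{lem}\label{inertia}
There is $\gamma\in\Delta$, $\gamma\neq1$, such that for every open $H$ and every power $\gamma^j\in H$, the class of $\gamma^j$ in $T_H/p$ is small.
\end{lem}
\begin{proof}
We work over $\Lb$. Let $\cX_H$ be any semistable model of $X_H$. Then $H^1(\cX_H,\cO)$ is the unit ball of $\Lie J_H=H^1(X_H,\cO)$. The characters $\chi:H\to\Z/p$ are the vectors of $H^1(X_H,\cO)$ fixed by Frobenius, and $\omega_d(\chi)=\pm\chi(d)$. The characters in the unit ball are those whose cover extends to an \'etale cover of $\cX_H$. We call them integral.

Suppose that $\chi(d)=0$ for all integral $\chi$. We claim that $d$ is small. Since $\omega_d$ is fixed by the Cartier operator, $\omega_d(Fv)=\omega_d(v)^p$ for $v\in H^1(X_H,\cO)$. So $|\omega_d|\leq1$, and the reduction of $\omega_d$ kills the part of $H^1(\cO)$ of the special fibre on which $F$ is nilpotent. The complementary part is spanned by the reductions of integral characters. So the reduction of $\omega_d$ is zero, as claimed.

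By the choice of $L$, some character of $\Delta$ is not integral. Let $X_1\to X_\Lb$ be its cover, with group $G=\Z/p$. Choose a semistable model $\cX_1$ on which $G$ acts without exchanging the two branches at any node. If $G$ acted freely on the special fibre, then $\cX_1\to\cX_1/G$ would be an \'etale cover of a semistable model of $X_\Lb$, which is excluded. So $G$ fixes a closed point of the special fibre and a branch through it. These define a $G$-invariant valuation of rank two on $\Lb(X_1)$, which extends that of $\Lb$ and has residue field $\overline\F_p$.

Extend this valuation to $\Lb(\tX)$, and let $I\subset\Delta$ be the decomposition group. It surjects onto $G$, and it equals the inertia group because the residue field is algebraically closed. The valuation has a centre on each $\cX_H$. Hence every integral character of $H$ vanishes on $I\cap H$, and any $\gamma\neq1$ in $I$ has the required property.
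\end{proof}

\begin{lem}\label{faithful}
The group $\Delta$ acts faithfully on the small elements.
\end{lem}
\begin{proof}
Let $N$ be the kernel of the action, and let $\langle\gamma\rangle$ be the closed subgroup generated by the element of Lemma \ref{inertia}. A non-zero character $\langle\gamma\rangle\to\Z/p$ extends to some open subgroup $H_0\supset\langle\gamma\rangle$. So $\gamma$ is the first element of a basis of $H_0$.

Let $H$ be open and normal in $H_0$, and let $j$ be the order of $\gamma$ in $H_0/H$. The class of $\gamma^j$ in $T_H/p$ is small, and its first Fox coordinate is $1+\gamma+\dots+\gamma^{j-1}\in\F_p[H_0/H]$. An element of $H_0$ that fixes this class must lie in $\langle\gamma\rangle H$. As $H$ is arbitrary, $N\cap H_0\subset\langle\gamma\rangle$. A free pro-$p$ group of rank at least two has no non-trivial normal procyclic subgroup, so $N\cap H_0=1$. Then $N$ is finite, and hence trivial.
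\end{proof}

\begin{prop}\label{generate}
The ratios $\omega_d/\omega_{d'}$, for small $d$ and $d'\neq0$, generate the function field $\Lb(\tX)$ over $\Lb$. The same holds for $\tY$.
\end{prop}
\begin{proof}
Let $\mathcal F$ be the field that they generate. Since $\Delta$ is a pro-$p$ group, it fixes some small $d_0\neq0$. The functions $\omega_d/\omega_{d_0}$ and Lemma \ref{faithful} show that $\Delta$ acts faithfully on $\mathcal F$. So $\mathcal F$ is Galois with group $\Delta$ over $\mathcal F^\Delta\subset\Lb(X)$, and $\mathcal F^\Delta$ is the function field of a smooth projective curve $C$.

As $\tX\to X_\Lb$ is unramified, the ramification indices of $\mathcal F/\mathcal F^\Delta$ are at most the degree of $X_\Lb\to C$. So the inertia groups are finite, and they are trivial because $\Delta$ is torsion free. Thus $\Delta$ is a quotient of $\pi_1(C)$, and $C$ has genus at least $g$. By the Hurwitz formula, $X_\Lb\to C$ is purely inseparable.

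If its degree were greater than one, then $\mathcal F$, being separable over $\Lb(C)$, would consist of $p$-th powers in $\Lb(\tX)$. We could then write $\omega_d=h^p\omega_{d_0}$ for each small $d$. The Cartier operator would give $h^p=h$, and so $\mathcal F=\Lb$. This contradicts faithfulness. Hence $C=X_\Lb$ and $\mathcal F=\Lb(\tX)$. The argument uses only Lemma \ref{faithful}, so it applies to $Y$ as well.
\end{proof}

\subsection{An estimate from Raynaud's uniformisation}

\begin{lem}\label{estimate}
Let $L_1/L$ be a finite separable extension with uniformiser $t_1$, and let $B$ be an abelian variety over $L_1$ with semistable reduction. Let $\chi:B[F]\to\mu_p$ be a character over $L^s$, with derivative $\omega$. For $z\in B^{(p)}(L_1)$, let $f\in L^{s\times}$ represent the push-out of the torsor $F^{-1}(z)$ by $\chi$. Then
$$\Big|\frac{t_1}{f}\frac{df}{dt_1}\Big|\leq|\omega|^p.$$
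\end{lem}
\begin{proof}
We may pass to an unramified extension of $L_1$. By Raynaud's theorem \cite{Ra,BL}, we may then assume that $B=\widetilde B/\Lambda$ as a rigid analytic group. Here $\Lambda$ is a constant lattice, and $\widetilde B$ is an extension of an abelian scheme by a split torus over the valuation ring, with the same formal completion as the semi-abelian model of $B$.

Put $L_2=L_1^{1/p}$ and $t_2=t_1^{1/p}$. Let $\partial_2=t_2\,d/dt_2$, which is an $L_1$-linear derivation of $L_2$. For a smooth commutative algebraic or analytic group over $L_1$, and a point $w$ with values in $L_2$, put
$$\ell(w)=(1+\epsilon\partial_2)(w)-w,\qquad\epsilon^2=0.$$
This lies in the Lie algebra tensored with $L_2$. The map $\ell$ is additive and functorial in the group.

The torsor $F^{-1}(z)$ has a point $w\in B(L_2)$, and its push-out has the point $f^{1/p}$. The map between these torsors is $\chi$-equivariant and defined over $L^s$. Therefore
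$$\omega(\ell(w))=\frac{\partial_2(f^{1/p})}{f^{1/p}}=\Big(\frac{t_1}{f}\frac{df}{dt_1}\Big)^{1/p}.$$
It remains to show that $|\ell(w)|\leq1$. Since $\Lambda$ is constant, $w$ lifts to $\widetilde B(L_2)$. The lift is the sum of an integral point and a point of the torus. On integral points $|\ell|\leq1$, because $\partial_2$ preserves the valuation ring. On the torus $|\ell|\leq1$, because $|\partial_2h/h|\leq1$ for all $h\in L_2^\times$.
\end{proof}

\section{The anabelian theorem for ordinary curves}\label{proof}

Let $\partial$ be the derivation $t\,d/dt$ of $L^s$. For $u\in\M_X[p]$ and $\tilde x\in\tX(L^s)$, let $f\in L^{s\times}$ represent $u(\tilde x)$, and put
$$\lambda(u,\tilde x)=\partial f/f\in L^s.$$
We use the same notation for $Y$.

\begin{prop}\label{approx}
Let $u_1,\dots,u_n\in\M_X[p]$ have small images $d_1,\dots,d_n$, and let $\tilde x\in\tX(L^s)$. Then there are points $\tilde y_N\in\tY(L^s)$ such that
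$$\lambda(\varphi u_i,\tilde y_N)\longrightarrow\lambda(u_i,\tilde x)\quad\text{as }N\to\infty,\quad\text{for all }i.$$
\end{prop}
\begin{proof}
As $\varphi$ is the identity on $A$, we may subtract constants and assume that $u_i(\tilde x)=0$. Choose $H$ such that each $d_i$ lies in $T_H/p$ and $|\omega_{d_i}|\leq\varrho<1$ on $J_H$. Choose a finite separable extension $L'/L$ such that the stabiliser of $\tilde x$ gives a section $s:G_{L'}\to\Pi$ whose image normalises $H$. Let $X',Y'$ be the corresponding covers for $H\cdot s(G_{L'})$, and let $x\in X'(L')$ be the image of $\tilde x$. Enlarging $L'$, we may assume that the Jacobian $J$ of $X'$ has semistable reduction.

Put $\Pi_N=H(N)\cdot s(G_{L'})$. The curve $\tX/\Pi_N$ has an $L'$-point. By Corollary \ref{tamepoint}, the curve $\tY/\Pi_N$ has a point over a tamely ramified extension $L_N$ of $L'$. Let $\tilde y_N\in\tY(L^s)$ lie above this point, and let $y\in Y'(L_N)$ be its image. The section $s':G_{L_N}\to\Pi$ given by $\tilde y_N$ has image in $\Pi_N$.

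Since $y^*\kappa_y=0$, Proposition \ref{kummer} shows that $y^*\Phi(\kappa_x)$ is the Kummer class of a point $x_0\in J(L_N)$. We compare these two $J[p^N]$-torsors over $L_N$ using Lemma \ref{pairs}. For the first, $Z$ is the set of lifts $\iota:\tX\to J^{(p^N)}$ of the Abel--Jacobi map, $G_{L_N}$ acts through $s'$, and
$$\theta(\iota)(a)=\varphi(\iota^*u_a)(\tilde y_N).$$
For the second, $Z$ is the fibre of $V^N$ above $x_0$, and $\theta(z)(a)=u_a(z)$. The lift $\iota$ with $\iota(\tilde x)=0$ is fixed by $H(N)$ and by $s(G_{L'})$, and hence by $s'(G_{L_N})$. So it corresponds to a \emph{rational} point $z\in J^{(p^N)}(L_N)$, and
\begin{equation}\label{value}
\varphi(\iota^*u_a)(\tilde y_N)=u_a(z)\qquad\text{for all }a\in T_H/p^N.
\end{equation}

Let $a\in T_H/p^N$ reduce to $d_i$ modulo $p$. The class $p^{N-1}\iota^*u_a$ lifts $d_i$ and vanishes at $\tilde x$, so it equals $u_i$. Put $B=J^{(p^{N-1})}$. The character $p^{N-1}a$ of $J[F^N]$ is the composite of $F^{N-1}:J[F^N]\to B[F]$ with the Frobenius twist $\chi=d_i^{(p^{N-1})}$. The derivative of $\chi$ has norm $|\omega_{d_i}|^{p^{N-1}}$. Multiplying \eqref{value} by $p^{N-1}$, we see that $(\varphi u_i)(\tilde y_N)$ is the push-out of $F^{-1}(z)\subset B$ by $\chi$. Let $t_N$ be a uniformiser of $L_N$. Lemma \ref{estimate} gives
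$$|\lambda(\varphi u_i,\tilde y_N)|\leq|\partial t_N/t_N|\cdot\varrho^{p^N}.$$
Since $L_N/L'$ is tamely ramified, $|\partial t_N/t_N|=|\partial t'/t'|$ for a uniformiser $t'$ of $L'$. This does not depend on $N$, so the right side tends to zero.
\end{proof}

\begin{prop}\label{relations}
Let $d_1,\dots,d_n$ be small, and let $\Psi$ be a homogeneous polynomial over $\Lb$. Then
$$\Psi(\omega^X_{d_1},\dots,\omega^X_{d_n})=0\quad\text{if and only if}\quad\Psi(\omega^Y_{d_1},\dots,\omega^Y_{d_n})=0.$$
\end{prop}
\begin{proof}
By symmetry, it suffices to assume the relation for $Y$ and to prove it for $X$. Choose lifts $u_i\in\M_X[p]$ of the $d_i$, and choose $H$ such that the $u_i$ and $\varphi u_i$ come from $X_H$ and $Y_H$. Write $\lambda(y)\in(L^s)^n$ for the vector with entries $\lambda(\varphi u_i,y)$, and $\lambda(x)$ for the vector with entries $\lambda(u_i,x)$.

Consider an affine open subset of $Y_H$ with an \'etale coordinate $\zeta$, on which each $\varphi u_i$ is given by a unit $f_i$. The module of absolute differentials is free on $d\zeta$ and $dt/t$. So $df_i/f_i=g_i\,d\zeta+h_i\,dt/t$ for regular functions $g_i$ and $h_i$, and
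\begin{equation}\label{chain}
\lambda(y)_i=g_i(y)\,\partial(\zeta(y))+h_i(y).
\end{equation}
The relative differentials $g_i\,d\zeta$ are the $\omega^Y_{d_i}$, up to a common non-zero scalar. Hence $\Psi(g_1,\dots,g_n)=0$. Since $Y_H$ is projective, $Y_H(L^s)$ is a finite union of subsets, each contained in such an open set, on which the $h_i$ are bounded. So $\lambda(y)$ stays within a bounded distance of the cone $\Psi=0$. Thus there is a constant $C$ such that
\begin{equation}\label{bound}
|\Psi(v)|\leq C\,(1+|v|)^{\deg\Psi-1}
\end{equation}
for all $v=\lambda(y)$. By Proposition \ref{approx}, \eqref{bound} also holds for all $v=\lambda(x)$ with $x\in X_H(L^s)$.

Now take a chart of $X_H$ of the same kind, again with functions denoted by $\zeta,g_i,h_i$, and fix an $L^s$-point $x$ in it. For $j>0$ prime to $p$, let $\eta_j\in L^s$ be a root of $\eta^p-t^{pj}\eta=t^j$. Then
$$|\eta_j|=|t|^{j/p}\longrightarrow0,\qquad|\partial\eta_j|=|t|^{j-pj}\longrightarrow\infty.$$
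Since $\zeta$ is \'etale, for large $j$ there are points $x_j\in X_H(L^s)$ tending to $x$ with $\zeta(x_j)=\zeta(x)+\eta_j$. By \eqref{chain} for $X$, the vectors $\lambda(x_j)/\partial\eta_j$ tend to $(g_i(x))_i$. Dividing \eqref{bound} by $|\partial\eta_j|^{\deg\Psi}$ and taking the limit gives $\Psi(g_1(x),\dots,g_n(x))=0$. As $x$ was arbitrary, the relation holds for $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove existence, with the normalisation of Section \ref{norm}. By Proposition \ref{relations}, the rule $\omega_d^X\mapsto\omega_d^Y$ is a $\Delta$-equivariant isomorphism between the graded $\Lb$-algebras generated by the differentials of small elements. By Proposition \ref{generate}, it induces a $\Delta$-equivariant isomorphism $\Lb(\tX)\simeq\Lb(\tY)$. So there is an isomorphism $f:X_\Lb\to Y_\Lb$ that induces $\alpha|_{\Delta_X}$ up to conjugation. The scheme of isomorphisms from $X$ to $Y$ is finite and unramified over $K$, so $f$ is defined over $K^s$.

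We now return to the base field $K$. The map $\Aut(X_{K^s})\to\Out(\Delta_X)$ is injective. Indeed, an automorphism in the kernel fixes the $p$-power torsion points of the Jacobian. These are Zariski dense because the Jacobian is ordinary, and $\Aut(X_{K^s})$ acts faithfully on the Jacobian because $g\geq2$.

Since $\alpha|_{\Delta_X}$ commutes with the outer Galois actions, every Galois conjugate of $f$ induces the same outer isomorphism as $f$. So $f$ is defined over $K$. After conjugation by $\Delta_Y$, the maps $\alpha$ and $f_*$ agree on $\Delta_X$ and on the quotient $G_K$. As $\Delta_Y$ has trivial centre, they are equal. Undoing the normalisation gives the integers $m$ and $n$.

For uniqueness, suppose that an isomorphism $X^{(p^m)}\to Y^{(p^n)}$ induces $\alpha$. By \eqref{twist} we have $p^mQ^X_\Delta=p^nQ^Y_\Delta$. Since $Q^X_\Delta\neq0$, this determines $m-n$. The isomorphism is then unique by the injectivity above.
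\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) As $\Delta_X$ has trivial centre, the centraliser is the group of automorphisms of $\Pi_X$ over $G_K$ modulo conjugation by $\Delta_X$. A non-isotrivial curve is not isomorphic to $X^{(p^m)}$ for any $m>0$, since its moduli point is not defined over a finite field. So Theorem \ref{main} identifies this group with $\Aut_K(X)$.

(2) The isomorphism induces $\Pi_X\simeq\Pi_Y$ over $G_K$. In particular the $p$-ranks agree, so $Y$ is ordinary and Theorem \ref{main} applies.

(3) We use Pop's theorem, as Tsujimura does in \cite{Tsj}. Let $K'$ be the base field of $Y$. The absolute Galois group of an infinite finitely generated field has no non-trivial topologically finitely generated closed normal subgroup \cite[Proposition 16.11.6]{FJ}. The field $K$ is infinite, so $\Pi_X$ is not topologically finitely generated, and $K'$ is infinite too. It follows that the isomorphism carries $\Delta_X$ onto $\Delta_Y$, and so induces $G_K\simeq G_{K'}$. Pop's theorem \cite{Po1,Po2} says that every such isomorphism comes from an isomorphism of algebraic closures which identifies the perfect closures of $K$ and $K'$. Replace both fields by their compositum in this perfect closure. This changes neither the fundamental groups nor the perfections of the curves, and Theorem \ref{main} applies.
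\end{proof}

\end{document}
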